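\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ut}{\tilde u}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\fq}{\mathfrak q}

\begin{document}
\title[Spherically symmetric Euler flows outside a ball]
{Global Existence and $L^1$--Stability of Spherically Symmetric
Full Euler Flows in $BV$ outside a Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider spherically symmetric solutions of the three-dimensional full
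Euler equations outside a solid ball, with initial data that are small
weighted $BV$ perturbations of a gas at rest. The geometric source is not
integrable in the radius, so the global $BV$ theory of balance laws does not
apply. We prove that an entropy solution exists for all time, that its total
variation weighted by the radius stays small, and that its acoustic part
decays in a time-integrated sense. The solution is $L^1$--stable with a
constant independent of time, and it is unique among all entropy solutions of
small total variation. The velocity is first corrected by its own potential,
which removes the linear coupling of incoming and outgoing waves and turns
the slip condition into a damped ordinary differential equation. A Lyapunov
functional, with weights adapted to the reflection at the wall and to the
geometric spreading, then controls the distance between two front tracking
approximations.
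\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the global well-posedness of spherically symmetric gas
flows, with shocks and entropy waves, outside a solid ball in $\R^3$. For
$r>1$ such flows obey the full Euler system
\begin{equation}\label{euler}
\begin{cases}
\rho_t+(\rho u)_r=-\frac2r\rho u,\\[1mm]
(\rho u)_t+(\rho u^2+p)_r=-\frac2r\rho u^2,\\[1mm]
(\rho E)_t+\big(u(\rho E+p)\big)_r=-\frac2r u(\rho E+p).
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ the radial velocity, $p$ the pressure, and
$E=\frac12u^2+e$. The internal energy $e(v,S)$ is a smooth function of the
specific volume $v=1/\rho$ and the entropy $S$, with
\begin{equation}\label{eos}
p=-e_v>0,\qquad e_S>0,\qquad p_v<0,\qquad p_{vv}>0 .
\end{equation}
Every polytropic ideal gas with $\gamma>1$ satisfies \eqref{eos}. We describe
the state by $U=(u,p,S)$.

Spherical waves are a classical subject of gas dynamics \cite{CF}. Small
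smooth disturbances can break down in finite time (see \cite{Si}, and
\cite{ASY} for recent work), so a global theory has to admit shocks. For
planar flows with small $BV$ data, existence is due to Glimm \cite{Gl}, and
$L^1$--stability follows from the functional of Bressan--Liu--Yang
\cite{BLY,LY}; boundaries are treated in \cite{Am,DM,AMS}. With a source term,
this theory holds locally in time \cite{DH,CG}. It holds globally if the
source is suitably dissipative \cite{DH}, or small and integrable in space
\cite{Liu,AGG}. The source in \eqref{euler} is neither: it amplifies incoming
waves, and it converts each acoustic family into the other at the
non-integrable rate $1/r$.

For an isothermal gas, Makino--Mizohata--Ukai \cite{MMU} obtained global $BV$
solutions outside a ball from the special geometry of the shock curves. For
an isentropic gas, compensated compactness gives global weak solutions
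\cite{ChGl,Ts,CP}, but neither $BV$ bounds nor uniqueness.
Ginsberg--Rodnianski \cite{GR} proved the global stability of certain
two-shock configurations in an irrotational model, without symmetry. The work
closest to ours is that of T.~Yang \cite{Ya}, on small spherically symmetric
perturbations of a gas at rest outside a ball. He proved uniform $BV$ bounds
for a model problem in which all waves travel at constant speeds, by
exploiting cancellations between reflections of different orders. The problem
for the Euler equations themselves was left open there and, to our knowledge,
has remained open. We solve it here for the full system \eqref{euler}.

The data are as follows.
\begin{itemize}
\item[(i)] The background is a constant state $U_*=(0,p_*,0)$. Units are
chosen so that its density and sound speed equal $1$.
\item[(ii)] The initial state $U_0$ satisfies
\begin{equation}\label{eta}
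\eta:=\int_1^\infty r\,|\mathrm dU_0|+\int_1^\infty r\,|U_0-U_*|\dd r\ll1 .
\end{equation}
This holds for every small $BV$ perturbation supported in a fixed ball.
\end{itemize}
We supplement \eqref{euler} with
\begin{align}
&\textbf{Boundary Condition:}&& u(t,1+)=0,\label{bc}\\
&\textbf{Cauchy Condition:}&& U(0,\cdot)=U_0.\label{ic}
\end{align}

\begin{definition}[Entropy solutions]
A function $U$ with $U-U_*\in C([0,\infty);L^1(1,\infty))$ and
$\sup_t\TV\,U(t)<\infty$ is an entropy solution if
\begin{itemize}
\item[(i)] it solves \eqref{euler} in distributions and satisfies \eqref{ic},
as well as \eqref{bc} for a.e.\ $t$;
\item[(ii)] $(r^2\rho S)_t+(r^2\rho uS)_r\ge0$ in distributions.
\end{itemize}
\end{definition}

We prove that there are constants $\eta_0,\delta_0,C>0$, depending only on
the equation of state and $U_*$, with the following properties. If
$\eta\le\eta_0$, there is a global entropy solution, and (Theorem
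\ref{thm:ex})
\begin{equation}\label{main1}
\sup_{t\ge0}\int_1^\infty r\,|\mathrm dU(t)|
+\int_0^\infty\!\!\int_1^\infty r^{-1/2}
\Big(|\mathrm d(u,p)(t)|+|(u,p-p_*)|\dd r\Big)\dd t\le C\eta .
\end{equation}
In particular $|U-U_*|\le C\eta/r$. Two such solutions satisfy, for all
$t\ge0$ and $L\ge1$ (Theorem \ref{thm:st}),
\begin{equation}\label{main2}
\int_1^\infty r\,|(p-p',S-S')(t)|\dd r
+\frac1{\log 2L}\int_1^L r\,|(u-u')(t)|\dd r
\le C\int_1^\infty r\,|U_0-U_0'|\dd r .
\end{equation}
Finally, the solution is the only entropy solution with
$\sup_t\TV\,U(t)\le\delta_0$ (Theorem \ref{thm:un}).

The proof builds on an idea used by Chen--Kukreja \cite{CK}, following
Chen--Li \cite{CL}, for steady supersonic flow over a wall. The waves
approaching the wall and those leaving it receive different weights in the
Bressan--Liu--Yang functional. Since both solutions satisfy the slip
condition, the outgoing part of their difference is determined by the
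incoming part, and the wall becomes dissipative, although it is
characteristic. In our problem this cannot be done directly, because the
incoming wave produced by an outgoing one is too large to be estimated by its
absolute value.

We therefore replace $u$ by $u+\varphi/x$, where $\varphi$ is the velocity
potential and $x$ is a Lagrangian radius. This is suggested by the classical
fact that, in linear acoustics, $x\varphi$ solves the one-dimensional wave
equation. Since $\varphi$ is Lipschitz, the correction does not affect the
jump conditions. It makes the linear part of the source diagonal, and this
part is cancelled exactly by a weight that grows like $x$. A further term
$\pm\sqrt x$ in the weights, in the spirit of Morawetz's estimates \cite{Mo},
absorbs the nonlinear remainder. The wall now acts as a piston whose velocity
$b(t)$ solves a damped equation. We include $|b-b'|$ in the functional, with
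a weight between those of the outgoing and the incoming waves.

In \S2 we derive the corrected system and the wave estimates. The front
tracking scheme and its Glimm functional are given in \S3. The Lyapunov
functional is defined in \S4 and estimated in \S5. Existence and stability
are proved in \S6, and uniqueness in \S7.

Throughout, $C$, $c_0$, and $O(\cdot)$ refer to positive constants depending
only on the equation of state and $U_*$, and $\delta>0$ is a sufficiently
small constant of the same kind.

\section{Spherically Symmetric Euler Equations: Nonlinear Waves and Wave
Interactions}

\subsection{The corrected system}
Define the Lagrangian radius $x\ge1$ by $x^3=1+3\int_1^r\rho s^2\dd s$.
Regarding $v$ as a function of $x$, we have
\begin{equation}\label{J}
r^3=x^3+3\int_1^x(v-1)s^2\dd s,\qquad J:=\frac{r^2}{x^2},\qquad
J_x=\frac ax,\quad a:=2\big(vJ^{-1/2}-J\big).
\end{equation}
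This bi-Lipschitz change of variables preserves weak solutions and the
entropy inequality \cite{Wa}. It transforms the problem into
\begin{equation}\label{lag}
v_t-Ju_x=\frac{2uv}r,\qquad u_t+Jp_x=0,\qquad
E_t+J(pu)_x=-\frac{2puv}r,\qquad S_t\ge0,
\end{equation}
with $u(t,1+)=0$. Put $P=p-p_*$ and $c=\sqrt{-p_v}$, so that $c=1$ at $U_*$.
The new unknowns are suggested by
\begin{equation}\label{sub}
\varphi=-\int_x^\infty u\dd s,\qquad b=\varphi|_{x=1},\qquad
\psi=\frac\varphi x,\qquad \ut=u+\psi .
\end{equation}
They form a pair $X=(V,b)$, where $b\in\R$ and
\[
V=(w_1,S,w_3),\qquad w_1=\tfrac12(\ut-P),\quad w_3=\tfrac12(\ut+P),\qquad
w:=(w_1,w_3).
\]
For an arbitrary pair $X$ we define $r$, $J$, $a$ by \eqref{J}, and set
\begin{equation}\label{psi}
\psi(x)=\frac1{x^2}\Big(b+\int_1^xs\,\ut\dd s\Big),\qquad u=\ut-\psi,\qquad
N(x)=-\int_x^\infty\frac{aP}s\dd s .
\end{equation}
Then $(x\psi)_x=u$ and $N_x=J_xP$, and \eqref{psi} is consistent with
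\eqref{sub}. Let
\[
\cU(V)=\big(v,\ \ut,\ e+\tfrac12\ut^2\big),\qquad \cF(V)=(-\ut,\ p,\ p\ut)
\]
be the conserved quantities and fluxes of planar Lagrangian gas dynamics. The
corrected system is
\begin{gather}
\cU(V)_t+J\cF(V)_x=(g_v,\ g_u,\ \ut g_u-pg_v),\qquad
g_v=\frac{2uv}r-J\frac{u-\psi}x,\quad g_u=\frac{N-JP}x,\label{sys}\\
\ut(t,1+)=b(t),\qquad \dot b=-P(t,1+)+N(t,1).\label{sysb}
\end{gather}
In the variables $(\ut,P,S)$ the source is $(g_u,-c^2g_v,0)$. Hence the right
side of \eqref{sys} equals $D\cU(V)G$, where
\begin{equation}\label{G}
G=-\frac{\Lambda V}x+R[X],\qquad
\Lambda=\operatorname{diag}(d_1,d_2,d_3)=\operatorname{diag}(-1,0,1),
\end{equation}
and $R=\big(\frac12(R_u-R_P),\,0,\,\frac12(R_u+R_P)\big)$ with
\begin{equation}\label{R}
xR_u=(1-J)P+N,\qquad
xR_P=\big(1-c^2(2vJ^{-1/2}-J)\big)\ut+c^2a\psi .
\end{equation}
The point is that $R$ contains no linear terms. For $V$ vanishing at infinity
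we use the quantities
\begin{align*}
\|X\|_0&=|b|+\int_1^\infty x|V|\dd x,&
\|V\|_1&=\int_1^\infty x\,|\mathrm dV|,\\
D_0(X)&=|b|+\int_1^\infty x^{-1/2}|w|\dd x,&
D_1(V)&=\int_1^\infty x^{-1/2}|\mathrm dw|,
\end{align*}
and $D(X)=D_0(X)+D_1(V)$. The entropy does not enter $D$.

\begin{lemma}\label{lem:R}
Let $\|X\|_0+\|V\|_1\le\delta$ and $\|X'\|_0+\|V'\|_1\le\delta$. Then
\begin{gather}
x^{-1}|V|+|J-1|+|J_x|+|\psi|+|R|\le C\delta x^{-2},\label{pw}\\
\int_1^\infty x\,|\mathrm dR|+|N(1)|\le C\delta D(X),\label{Rbv}\\
|J-J'|+|\psi-\psi'|\le Cx^{-2}\|X-X'\|_0,\label{dJ}\\
\int_1^\infty x|R-R'|\dd x+|N(1)-N'(1)|
\le C\delta D_0(X-X')+C\big(D(X)+D(X')\big)\|X-X'\|_0.\label{dR}
\end{gather}
\end{lemma}

\begin{proof}
We have $x|V(x)|\le\|V\|_1$. Estimates \eqref{pw} and \eqref{dJ} then follow
from \eqref{J}, \eqref{psi}, and \eqref{R}. Put $m=|w|+|\psi|$. By
\eqref{psi}, Fubini's theorem, and
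$|w(x)|/x\le\int_x^\infty|\mathrm d(w/s)|$,
\begin{equation}\label{m}
\int_1^\infty x^{-1/2}m\dd x\le CD_0(X),\qquad
\sup_x\frac mx\le CD(X),\qquad |\psi_x|\le\frac{Cm}x .
\end{equation}
The first bound also applies to $X-X'$, since $\psi$ is linear in $X$.

Each of $xR_u-N$, $xR_P$, and $xN_x$ is a sum of products $Z$ with two
factors. One factor is $\ut$, $P$, or $\psi$. The other is a smooth function
of $(V,J)$ that vanishes at $(0,1)$. By \eqref{pw},
\begin{align*}
|Z|&\le C\delta m/x,\\
|\mathrm dZ|&\le C\delta x^{-1}\big(|\mathrm dw|+|\psi_x|\dd x\big)
+Cm\big(|\mathrm dV|+\delta x^{-2}\dd x\big),\\
|Z-Z'|&\le C\delta x^{-1}\big(|w-w'|+|\psi-\psi'|\big)
+Cm'\big(|V-V'|+|J-J'|\big),
\end{align*}
where at a jump $m$ is the larger one-sided value. By \eqref{m} and
\eqref{dJ}, the integrals of the first two lines are at most $C\delta D(X)$,
and the integral of the third is bounded by the right side of \eqref{dR}. To
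conclude, use $x|\mathrm dR|\le|\mathrm d(xR)|+|R|\dd x$ and
$|N(1)|+\int|N|\dd x\le2\int|xN_x|\dd x$, together with the same inequality
for $N-N'$.
\end{proof}

\begin{lemma}\label{lem:eq}
Let $X(t)$ be Lipschitz in $t$ with values in $L^1\times\R$, with
$\|X\|_0+\|V\|_1\le\delta$. If $X$ solves \eqref{sys}--\eqref{sysb} and
$S_t\ge0$, then $(u,p,S)$ solves \eqref{lag} with $u(t,1+)=0$.
\end{lemma}

\begin{proof}
By \eqref{psi}, $\psi$ is locally Lipschitz in $(t,x)$,
$\psi_x=(u-\psi)/x$, and $u(t,1+)=0$. Let
$\zeta=x(\psi_t-g_u)=x\psi_t+JP-N$. The second equation of \eqref{sys} gives
\[
\zeta_x=u_t+JP_x=g_u-\psi_t=-\zeta/x ,
\]
so $x\zeta$ depends on $t$ only. As $x\downarrow1$, $\zeta$ tends, in
distributions in $t$, to $\dot b+P(t,1+)-N(t,1)=0$. Hence $\psi_t=g_u$, and
the first two equations of \eqref{lag} follow. The third follows from
\[
\big(e+\tfrac12\ut^2\big)_t+J(p\ut)_x
=E_t+J(pu)_x+\psi(u_t+Jp_x)+\ut\psi_t+Jp\psi_x .\qedhere
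\]
\end{proof}

\subsection{Nonlinear waves}
The planar system $\cU_t+\cF_x=0$ has speeds $-c,0,c$. The first and third
(acoustic) fields are genuinely nonlinear, and the second is linearly
degenerate. We parametrize the Lax curves and the Hugoniot curves
$H_i(\sigma)$ by
\[
\sigma=p^l-p^r\ \ (i=1),\qquad \sigma=S^r-S^l\ \ (i=2),\qquad
\sigma=p^r-p^l\ \ (i=3),
\]
where $l$ and $r$ denote the left and right states. Shocks have $\sigma<0$,
and $H_i(-\sigma)H_i(\sigma)V=V$. A $2$-wave changes $S$ only.

Two nearby states $V,V'$ determine the strengths
$\sigma(V,V')\in\R^3$ in their Riemann problem. They also determine the
Hugoniot strengths $q(V,V')\in\R^3$, through
$V'=H_3(q_3)H_2(q_2)H_1(q_1)V$. Both maps are $C^2$.

\begin{lemma}\label{lem:q}
Let $\fq$ denote either $\sigma$ or $q$. Let $x\ge1$, $0<h\le1$, and
$|V|+|V'|\le C\delta/x$. Then
\begin{equation}\label{q0}
|\fq(V,V')-(V'-V)|\le C\delta x^{-1}|w'-w| .
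\end{equation}
In particular, $|\fq_1|+|\fq_3|$ is comparable with $|w'-w|$. If moreover
$|G|+|G'|\le C\delta x^{-2}$ and $G'-G=-\Lambda(V'-V)/x+\xi$, then
\begin{equation}\label{q1}
\fq_i(V+hG,V'+hG')=\Big(1-\frac{d_ih}x\Big)\fq_i(V,V')
+O(h)\Big(\frac{\delta}{x^2}|w'-w|+|\xi|\Big).
\end{equation}
\end{lemma}

\begin{proof}
The function $\mathcal E(V,Y)=\fq(V,V+Y)-Y$ is $C^2$. It vanishes when
$Y_1=Y_3=0$, and $D_Y\mathcal E(0,0)=0$. Thus
$|D_Y\mathcal E|\le C(|V|+|Y|)$ and $|D_V\mathcal E|\le C(|Y_1|+|Y_3|)$. The
first bound gives \eqref{q0}. Together they show that $\mathcal E$ changes by
at most $Ch(\delta x^{-1}|G'-G|+|G||w'-w|)$ when $hG$ and $hG'$ are added to
the two states. With \eqref{q0}, this gives \eqref{q1}.
\end{proof}

\section{The Wave-Front Tracking Algorithm and the Weighted Glimm Functional}

\subsection{Construction of the approximations}
Let $h\le\delta$ with $1/h\in\mathbb N$, and put $t_j=jh$ and
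$\vartheta=h^4$. We construct approximate solutions for $t\le1/h$, using
operator splitting as in \cite{DH}. Divide $[1,\infty)$ into cells of length
$h$, and let $x_h$ be the left endpoint of the cell containing $x$. Let
$\Pi_hg$ equal the cell averages of $g$ for $x<1+1/h$, and zero beyond. If
$g$ vanishes at infinity, then
\begin{equation}\label{Pi}
\int x|\Pi_hg|\dd x\le2\int x|g|\dd x,\qquad
\int x\,|\mathrm d\Pi_hg|\le C\int x\,|\mathrm dg| .
\end{equation}

Let $(\bar V,\bar b)$ be obtained from $U_0$ by \eqref{sub}, and start from
$X_0=(\Pi_h\bar V,\bar b)$. Since $\int|\varphi|\dd x\le\int x|u|\dd x$ and
$x|\psi_x|\le|u|+|\psi|$, we have
\begin{equation}\label{init}
\|X_0\|_0+\|V_0\|_1\le C\eta,\qquad
\|X_0-X_0'\|_0\le C\int_1^\infty x|U_0-U_0'|\dd x ,
\end{equation}
where both initial states are written in their Lagrangian variables. Given
$X_j=(V_j,b_j)$, we proceed in two steps.

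\smallskip
\emph{Step 1: Front tracking.} Let $J_j$ be computed from $V_j$. On
$[t_j,t_{j+1})$ we solve
\[
\cU_t+J_j(x)\cF_x=0,\qquad \ut(t,1+)=b_j,\qquad V(t_j)=V_j .
\]
In the variable $\int_1^x\mathrm ds/J_j$ this is the planar system with a
piston of constant velocity. We use the front tracking algorithm of
\cite[Chapter 7]{Br}, with reflection at the wall as in \cite{Am} and
\cite[\S3]{CK}. At time $t_j$, all jumps are resolved by the accurate solver,
and the wall emits a $3$-wave of strength $O(|\ut(1+)-b_j|)$. The wall turns
each arriving $1$-front into one $3$-front, and no other front reaches it. So
the arguments of \cite[\S7.3]{Br} apply once the $1$-fronts are given a larger
weight. For small total variation they yield the following properties.
\begin{itemize}
\item[(F1)] There are finitely many fronts and finitely many events. An event
is a collision of two fronts or a reflection, and none occurs at $t_{j+1}$.
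\item[(F2)] The two states of a physical front $\alpha$, of family $k_\alpha$
and strength $\sigma_\alpha$, are joined by a Lax curve. Rarefaction fronts
have strength at most $\vartheta$. The $2$-fronts are at rest. Acoustic
fronts have speed $\dot x_\alpha=J_j(x_\alpha)(\lambda_\alpha+O(\vartheta))$.
Here $\lambda_\alpha$ is the speed of the Hugoniot jump with the same left
state, family, and strength.
\item[(F3)] Non-physical fronts have speed $2J_j$ and total strength at most
$\vartheta$. They do not change the strengths of the physical fronts they
cross.
\item[(F4)] Colliding physical fronts $\alpha,\beta$ are approaching, and the
total signed strength of each family changes by
$O(|\sigma_\alpha\sigma_\beta|)$. A $1$-front of strength $\sigma$ is
reflected as a $3$-front of strength $(1+O(\delta))\sigma$.
\end{itemize}
As usual, physical fronts with $x_\alpha<x_\beta$ are \emph{approaching} if
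$k_\alpha>k_\beta$, or if $k_\alpha=k_\beta\ne2$ and one of them is a shock.
We write $X(t)=(V(t),b_j)$ on $[t_j,t_{j+1})$, and $X_j^-=X(t_{j+1}-)$.

\smallskip
\emph{Step 2: Restart.} We set
\begin{align}
V_{j+1}&=V_j^-+hG_j,\qquad
G_j=-\frac{\Lambda V_j^-}{x_h}+\Pi_hR[X_j^-],\label{restart}\\
b_{j+1}&=b_j-\int_{t_j}^{t_{j+1}}P(t,1+)\dd t+hN[X_j^-](1).\label{bnew}
\end{align}

All fronts lie in $x\le5/h$. Let $\mathcal R_j$ be the total strength of the
$1$-fronts reflected during $(t_j,t_{j+1})$, and let $\mathcal R(T)$ be the
total up to time $T$. Define
\[
\mathcal B(T)=\sup_{t\le T}\big(\|X(t)\|_0+\|V(t)\|_1\big)
+\sum_{t_{j+1}\le T}hD(X_j^-)+\int_0^TD_1(V(t))\dd t+\mathcal R(T).
\]
For now we assume
\begin{equation}\label{H}
\mathcal B(T)\le\delta,\qquad T\le1/h .
\end{equation}
This assumption is removed in Lemma \ref{lem:boot}.

\subsection{The weights}
Let $\tau=t-t_j\in[0,h]$ and $(K_1,K_2,K_3)=(120,1,1)$. Define
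\begin{equation}\label{omega}
\omega_i(\tau,x)=K_i(x-d_i\tau)+d_i\sqrt x-\frac{3d_i^2\tau}{4\sqrt x}.
\end{equation}
Thus $\omega_2=x$. For small $h$, direct computation gives
\begin{gather}
x\le\omega_i\le120x,\qquad|\partial_x\omega_i|\le C,\qquad
\omega_1(\tau,1)\ge119,\qquad\omega_3(\tau,1)\le2,\label{om1}\\
(\partial_\tau+d_i\partial_x)\omega_i\le-\frac{d_i^2}{5\sqrt x},\label{om2}\\
\Big(1-\frac{d_ih}x\Big)\omega_i(0,x)=\omega_i(h,x)-\frac{d_i^2h}{4\sqrt x}.
\label{om3}
\end{gather}
By \eqref{om2} the weights decrease during Step 1. By \eqref{om3} and
\eqref{q1}, their jump at a restart more than compensates the linear source.

\subsection{Glimm's functional}
For each physical front put
$\beta_\alpha=\omega_{k_\alpha}(\tau,x_\alpha)\sigma_\alpha$, and let
\[
\mathcal V=\sum_\alpha|\beta_\alpha|,\qquad
\mathcal Q=\sum_{\alpha,\alpha'\ \mathrm{approaching}}
|\beta_\alpha\beta_{\alpha'}|,\qquad
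\mathcal G=\mathcal V+C_0\mathcal Q ,
\]
with $C_0$ large. Let $\nu_j$ be the sum, over all points and families, of the
absolute changes of the physical strengths at time $t_{j+1}$. It includes the
wave emitted by the wall.

\begin{lemma}\label{lem:glimm}
Under \eqref{H}, we have $\sum_{t_{j+1}\le T}\nu_j\le C\delta$ and
\begin{equation}\label{glimm}
\sup_{t\le T}\|V(t)\|_1+\sum_{t_{j+1}\le T}hD_1(V_j^-)
+\int_0^TD_1\dd t+\mathcal R(T)
\le C\Big(\eta+h+\sum_{t_{j+1}\le T}hD_0(X_j^-)\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{H}, $\mathcal V\le C\delta$. By (F3),
$\|V\|_1\le C\mathcal V+Ch^3$. We follow the changes of $\mathcal G$.

\emph{Case 1: Between events.} By \eqref{pw}, an acoustic front has
$|\dot x_\alpha-d_{k_\alpha}|\le C(\delta/x_\alpha+\vartheta)$. By
\eqref{om2}, its weight decreases at a rate of at least
$1/(6\sqrt{x_\alpha})$. The weights of the $2$-fronts are constant. Hence
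$\dot{\mathcal G}\le-c_0D_1(V(t))+C\vartheta$.

\emph{Case 2: Two physical fronts of strengths $\sigma,\sigma'$ collide at
$x$.} By (F4) and \eqref{om1}, $\mathcal V$ increases by at most
$Cx|\sigma\sigma'|$, and $\mathcal Q$ changes by at most
$(-x^2+C\delta x)|\sigma\sigma'|$. So $\mathcal G$ decreases if $C_0$ is
large. Collisions with non-physical fronts leave $\mathcal G$ unchanged.

\emph{Case 3: A front of strength $\sigma$ is reflected.} By \eqref{om1},
$\mathcal V$ decreases by at least $115|\sigma|$, while $\mathcal Q$ increases
by at most $C\delta|\sigma|$. So $\mathcal G$ decreases by at least
$|\sigma|$.

\emph{Case 4: Restart.} We omit the argument $X_j^-$ of $D_0$, $D_1$, and $D$.
Resolving the non-physical jumps into waves adds a weighted strength
$O(h^3)$. Next, let $[\,\cdot\,]$ denote the jump at a point $y>1$, and write
$[G_j]=-\Lambda[V_j^-]/y+\xi_y$. By \eqref{restart},
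\[
|\xi_y|\le Chy^{-2}|[w]|+|[\Pi_hR]|
+Chy^{-2}|w(y-)|\,\mathbf 1_{\{y\text{ is a grid point}\}} .
\]
The sum of $h|w(y-)|/y$ over the grid points is at most $C(D_0+hD_1)$. With
\eqref{Rbv} and \eqref{Pi}, this gives
$\sum_yy|\xi_y|\le C(D_0+\delta D_1)$. Also $|G_j|\le C\delta x^{-2}$. By
\eqref{q1} and \eqref{om3}, the new strengths at $y$ satisfy
\begin{equation}\label{news}
\omega_i(0,y)\sigma_i^{\rm new}
=\Big(\omega_i(h,y)-\frac{d_i^2h}{4\sqrt y}\Big)\sigma_i+\epsilon_{y,i},
\qquad \sum_{y,i}|\epsilon_{y,i}|\le Ch(D_0+\delta D_1).
\end{equation}
At the wall, the new trace of $\ut$ is
$b_j-hP(t_{j+1}-,1+)+h(\Pi_hR_u)(1+)$. During Step 1 the trace of $P$ changes
only at reflections. Comparing with \eqref{bnew} and using \eqref{Rbv}, we see
that the wall emits a wave of strength at most $Ch(\mathcal R_j+\delta D)$.

Now $\mathcal Q$ is a quadratic form, with coefficients $0$ or $1$, in the
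positive and negative parts of the weighted strengths. Its increase is
therefore at most $C\delta$ times the sum of the errors just listed.
Altogether, for small $\delta$,
\[
\mathcal G(t_{j+1}+)-\mathcal G(t_{j+1}-)
\le-c_0hD_1+Ch(D_0+\mathcal R_j)+Ch^3 .
\]
The same estimates give $\nu_j\le Ch(D+\mathcal R_j)+Ch^3$.

There are at most $h^{-2}$ restarts, and $\mathcal G(0+)\le C\eta$. The term
$Ch\mathcal R_j$ is absorbed by the gain in Case 3. Adding the four cases
proves \eqref{glimm}, and \eqref{H} gives the bound on $\sum\nu_j$.
\end{proof}

\section{The Lyapunov Functional for the Weighted $L^1$--Distance between Two
Solutions}

Let $X$ and $X'$ be two approximations with the same $h$, both satisfying
\eqref{H}. We write $\Delta f=f'-f$. Let $q_i(t,x)$ be the Hugoniot strengths
of $(V,V')$, and let $s_i(t,x)$ be the corresponding speeds. Then $s_2=0$ and
$|s_i-d_i|\le C\delta/x$.

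Following \cite{BLY}, we set
\[
W_i=1+\kappa_1A_i+\kappa_2\big(Q(V)+Q(V')\big).
\]
Here $Q=\sum|\sigma_\alpha\sigma_{\alpha'}|$ is the unweighted sum over
approaching pairs, and
\[
A_i(x)=\sum_{x_\alpha<x,\ k_\alpha>i}|\sigma_\alpha|
+\sum_{x_\alpha>x,\ k_\alpha<i}|\sigma_\alpha|+A_i^\circ(x),
\]
where the sums run over the physical fronts of both solutions. We take
$A_2^\circ=0$. For $i=1,3$, $A_i^\circ(x)$ is the total strength of
\begin{itemize}
\item the $i$-fronts of $V'$ to the left of $x$ and those of $V$ to the right,
if $q_i(x)\ge0$;
\item the $i$-fronts of $V$ to the left of $x$ and those of $V'$ to the right,
if $q_i(x)<0$.
\end{itemize}
The constant $\kappa_1$ is fixed in Lemma \ref{lem:front}. We then take
$\kappa_2$ so large that, by (F4), no $W_i$ increases at a collision. Finally,
$\delta$ is so small that $1\le W_i\le2$, $\kappa_1|\sigma_\alpha|\le1$, and
$\kappa_1|q_i|\le1$.

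For $t=t_j+\tau\in[t_j,t_{j+1})$, the Lyapunov functional is
$\mathcal L=\Phi+24B$, where
\begin{align*}
\Phi(t)&=\sum_{i=1}^3\int_1^\infty\omega_i(\tau,x)\,W_i\,|q_i|\dd x,\\
B(t)&=\Big(1-\frac\tau2\Big)|\Delta b_j|+4\int_{t_j}^t|q_1(t',1+)|\dd t' .
\end{align*}
By \eqref{q0} and \eqref{om1},
\begin{equation}\label{equiv}
\|\Delta X(t)\|_0\le C\mathcal L(t),\qquad
\mathcal L(0)\le C\|\Delta X_0\|_0 .
\end{equation}

\section{The $L^1$--Stability Estimates}

\subsection{Estimates at a front}
For a physical front $\alpha$ of $V$ or $V'$, let $\pm$ denote the values on
its right and left, and put
\[
E_{\alpha,i}=W_i^+|q_i^+|(s_i^+-\lambda_\alpha)
-W_i^-|q_i^-|(s_i^--\lambda_\alpha).
\]
The next lemma is the estimate of \cite{BLY} with variable weights. We include
a proof because the ratios $\omega_i/\omega_k$ are not constant. The use of
the jump conditions in \eqref{mu} is close to the approach of Hu--LeFloch
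\cite{HL}.

\begin{lemma}\label{lem:front}
If $\kappa_1$ is large, then
$\sum_i\omega_i(\tau,x_\alpha)E_{\alpha,i}\le C\vartheta x_\alpha|\sigma_\alpha|$.
\end{lemma}

\begin{proof}
Write $k,\sigma,\lambda$ for $k_\alpha,\sigma_\alpha,\lambda_\alpha$. At a
rarefaction front we replace the right state by the Hugoniot state of the
same strength. This changes $E_{\alpha,i}$ by
$O(|\sigma|^3)=O(\vartheta|\sigma|)$. So we may assume that the jump
conditions hold with speed $\lambda$. Put
$\mu_i^\pm=q_i^\pm(s_i^\pm-\lambda)$ and $M=\sum_i|\mu_i^-|$. We claim that
\begin{equation}\label{Ei}
E_{\alpha,i}\le-\kappa_1|\sigma||\mu_i^-|+C_1|\sigma|M+C\vartheta|\sigma|,
\qquad i=1,2,3,
\end{equation}
with $C_1$ independent of $\kappa_1$ and $\kappa_2$. By \eqref{om1}, the lemma
then follows with $\kappa_1=360C_1$.

The jump of $\cU$ across the $i$-th Hugoniot wave is $q_i\mathbf r_i$, where
the vectors $\mathbf r_i$ are smooth functions of $(V,V')$ and are uniformly
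independent. The quantity
\[
(\cF-\lambda\cU)(V')-(\cF-\lambda\cU)(V)=\sum_i\mu_i\mathbf r_i
\]
is the same on both sides of the front. Since
$|\mathbf r_i^+-\mathbf r_i^-|\le C|\sigma|$, we obtain
\begin{equation}\label{mu}
|\mu_i^+-\mu_i^-|\le C|\sigma|M .
\end{equation}
Call $i$ \emph{negligible} if $|\mu_i^-|\le C|\sigma|(M+\vartheta)$. For such
$i$, \eqref{Ei} follows from \eqref{mu}, $W_i\le2$, and
$\kappa_1|\sigma|\le1$.

\emph{Case 1: $i\ne k$.} The numbers $s_i^\pm-\lambda$ have the sign of $i-k$.
If $q_i^+q_i^-\le0$, then $i$ is negligible by \eqref{mu}. Otherwise
$W_i^+-W_i^-=-\sgn(i-k)\kappa_1|\sigma|$, and
\[
E_{\alpha,i}=\sgn(i-k)\big(W_i^+|\mu_i^+|-W_i^-|\mu_i^-|\big)
\le-\kappa_1|\sigma||\mu_i^-|+2|\mu_i^+-\mu_i^-| .
\]

\emph{Case 2: $i=k=2$.} Here $\mu_2^\pm=0$.

\emph{Case 3: $i=k\ne2$.} Let $\iota=1$ for a front of $V'$, and $\iota=-1$
for a front of $V$. Put
\[
q=q_k^-,\qquad \hat q=q+\iota\sigma,\qquad M'=\sum_{l\ne k}|q_l^-|\le CM .
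\]
If $M'=\hat q=0$, the two solutions agree to the right of the front, so that
$q_k^+=0$ and $s_k^-=\lambda$. Also $q_k^+=\hat q$ if $\sigma=0$. At the
background state, the derivative of $s_k^--\lambda$ with respect to $q$ is
$-\frac\iota2\,\partial_pc$, and $\partial_pc>0$ by \eqref{eos}. Taylor's
formula therefore gives, with some $\theta\in[c_0,C]$,
\begin{equation}\label{tay}
|q_k^+-\hat q|\le C|\sigma|(M'+|\hat q|),\qquad
\iota\mu_k^-=-\theta q\hat q+O(|q|M').
\end{equation}
If $q_k^+\hat q\le0$, then $|\hat q|\le C|\sigma|M'$ and $|q|\le2|\sigma|$, so
$k$ is negligible. It is also negligible if $q=0$. In the remaining cases
$q\ne0$, and $q_k^+$ has the sign of $\hat q\neq0$.

If $q\hat q>0$, then $W_k^+-W_k^-=\iota\sgn(q)\kappa_1|\sigma|$. By \eqref{mu}
and \eqref{tay},
\[
E_{\alpha,k}=\kappa_1|\sigma|\,\iota\mu_k^-+O(|\sigma|M)
\le-\kappa_1|\sigma||\mu_k^-|+C\kappa_1|q||\sigma|M'+C|\sigma|M .
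\]
This is \eqref{Ei}, since $\kappa_1|q|\le1$.

If $q\hat q<0$, then $|q|,|\hat q|\le|\sigma|$. For a rarefaction,
$|\sigma|\le\vartheta$ and $k$ is negligible. For a shock,
$\sgn q=\iota=-\sgn q_k^+$, and so
\[
E_{\alpha,k}=-\iota\big(W_k^+\mu_k^++W_k^-\mu_k^-\big)
\le-2|\mu_k^-|+C|\sigma|M .
\]
This implies \eqref{Ei}, since $\kappa_1|\sigma|\le1$.
\end{proof}

\subsection{Evolution of the Lyapunov functional}

\begin{lemma}\label{lem:stab}
If $X$ and $X'$ satisfy \eqref{H}, then
\begin{equation}\label{stab}
\sup_{t\le T}\|\Delta X(t)\|_0+\sum_{t_{j+1}\le T}hD_0(\Delta X_j^-)
\le C\|\Delta X_0\|_0+Ch .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal L^*=\sup_{t\le T}\mathcal L(t)$. Between events, $\Phi$ is
Lipschitz in $t$. Write $J=J_j$, and recall that $J(1)=1$. Adding
$\sum_i(J\omega_iW_i|q_i|s_i)(1+)
+\sum_i\int_1^\infty\mathrm d(J\omega_iW_i|q_i|s_i)=0$
to the derivative of $\Phi$, we find for a.e.\ $t$
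\begin{equation}\label{dPhi}
\begin{split}
\dot\Phi={}&\sum_i\int_1^\infty
\big(\partial_\tau\omega_i+s_i(J\omega_i)_x\big)W_i|q_i|\dd x
+\sum_\alpha\sum_i\omega_i\big[W_i|q_i|(Js_i-\dot x_\alpha)\big]_\alpha\\
&+\sum_i\big(\omega_iW_i|q_i|s_i\big)(t,1+).
\end{split}
\end{equation}
Coinciding fronts of $V$ and $V'$ have equal speeds for a.e.\ $t$, and are
treated as consecutive jumps.

\emph{Case 1: Away from the fronts.} The integrand in \eqref{dPhi} vanishes
for $i=2$. For $i=1,3$, \eqref{pw} and \eqref{om2} give
$\partial_\tau\omega_i+s_i(J\omega_i)_x\le-1/(5\sqrt x)+C\delta/x\le0$.

\emph{Case 2: At the fronts.} The jump of $W_i|q_i|$ at a front is bounded by
a constant times its strength. So the non-physical fronts contribute
$O(h^3)$. For a physical front,
\[
\big[W_i|q_i|(Js_i-\dot x_\alpha)\big]_\alpha
=JE_{\alpha,i}+O(|\sigma_\alpha|)\,|J\lambda_\alpha-\dot x_\alpha| .
\]
The last factor is zero for $2$-fronts and $O(\vartheta)$ for acoustic fronts
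of $V$. By \eqref{dJ}, it is $O(\vartheta+x_\alpha^{-2}\|\Delta X_j\|_0)$ for
acoustic fronts of $V'$. By Lemma \ref{lem:front}, the sum over the fronts is
at most $CD_1(V'(t))\mathcal L^*+Ch^3$.

\emph{Case 3: At the wall.} The boundary conditions give
$\Delta w_1+\Delta w_3=\Delta b_j$. By \eqref{q0}, at $x=1+$,
\begin{equation}\label{wall}
|q_3|\le2|q_1|+2|\Delta b_j|,\qquad
|\Delta w_1|\le2|q_1|+\tfrac14|\Delta b_j| .
\end{equation}
The entropy wave does not contribute, since $s_2=0$. By \eqref{om1}, the last
sum in \eqref{dPhi} is at most
$5|q_3|-110|q_1|\le10|\Delta b_j|-100|q_1|$. Since
$24\dot B=-12|\Delta b_j|+96|q_1|$, Cases 1--3 give
\begin{equation}\label{dL}
\dot{\mathcal L}\le-2|\Delta b_j|+CD_1(V'(t))\mathcal L^*+Ch^3 .
\end{equation}

\emph{Case 4: At an event.} The states are continuous in $t$ with values in
$L^1$. At a collision the weights $W_i$ do not increase. At the reflection of
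a front of strength $\sigma$, they increase by at most $C|\sigma|$. So
$\mathcal L$ increases by at most $C|\sigma|\mathcal L^*$.

\emph{Case 5: At a restart.} We apply \eqref{q1} at each $x$, with
$\xi=\Pi_h\Delta R+(x^{-1}-x_h^{-1})\Lambda\Delta V$. By \eqref{om3}, and
since $h\le\delta$,
\[
\omega_i(0,x)q_i^{\rm new}
=\Big(\omega_i(h,x)-\frac{d_i^2h}{4\sqrt x}\Big)q_i+O(h)\epsilon(x),\qquad
\epsilon=\frac\delta x|\Delta w|+x|\Pi_h\Delta R| .
\]
If $q_i^{\rm new}q_i\le0$, the left side is $O(h)\epsilon(x)$. Otherwise
$W_i^{\rm new}\le W_i+C(\nu_j+\nu_j')$. Integrating in $x$, we obtain
\[
\Phi(t_{j+1}+)-\Phi(t_{j+1}-)\le C(\nu_j+\nu_j')\mathcal L^*
-c_0h\int_1^\infty\frac{|\Delta w|}{\sqrt x}\dd x+Ch\int_1^\infty\epsilon\dd x .
\]
Since $P=\ut-2w_1$, formula \eqref{bnew} gives
\[
\Delta b_{j+1}=(1-h)\Delta b_j
+2\int_{t_j}^{t_{j+1}}\Delta w_1(t,1+)\dd t+h\Delta N(1).
\]
By \eqref{wall}, $B(t_{j+1}+)\le B(t_{j+1}-)+h|\Delta N(1)|$. Finally, by
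\eqref{dR} and \eqref{Pi},
\[
\int_1^\infty\epsilon\dd x+|\Delta N(1)|
\le C\delta D_0(\Delta X_j^-)+C\big(D(X_j^-)+D(X_j'^-)\big)\mathcal L^* .
\]

We now add up. For each completed step, the negative terms in \eqref{dL} and
in Case 5 total at most $-c_0hD_0(\Delta X_j^-)$. They absorb the term
$C\delta hD_0(\Delta X_j^-)$. By \eqref{H} and Lemma \ref{lem:glimm}, all the
coefficients of $\mathcal L^*$ add up to at most $C\delta$. Hence, for
$t\le T$,
\[
\mathcal L(t)+\frac{c_0}2\sum_{t_{j+1}\le t}hD_0(\Delta X_j^-)
\le\mathcal L(0)+C\delta\mathcal L^*+Ch .
\]
For $C\delta\le\frac12$, this and \eqref{equiv} prove \eqref{stab}.
\end{proof}

\begin{lemma}\label{lem:boot}
If $\eta$ and $h$ are small enough, the approximation is defined up to time
$1/h$, and $\mathcal B(1/h)\le C(\eta+h)\le\delta$.
\end{lemma}

\begin{proof}
The pair $X'=0$ is itself an approximation, with $\mathcal B=0$. Suppose that
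\eqref{H} holds for $X$. Then Lemma \ref{lem:stab} and \eqref{init} bound
$\sup\|X\|_0+\sum hD_0(X_j^-)$ by $C(\eta+h)$. Inserting this in
\eqref{glimm} gives $\mathcal B(T)\le C_2(\eta+h)$.

The function $\mathcal B$ is continuous, except at events and restarts. At
these times it increases to at most $C_3(\mathcal B+h)$, by (F4) and Lemma
\ref{lem:R}; here $C_3\ge1$. Take $\eta$ and $h$ so small that \eqref{H} holds
initially and $C_3(C_2(\eta+h)+h)<\delta$. Then there is no first time at
which \eqref{H} fails. In particular, the total variation stays small enough
for Step 1 to be repeated.
\end{proof}

\section{Global Existence and Stability of Entropy Solutions}

\begin{theorem}\label{thm:ex}
Assume \eqref{eos}. There is $\eta_0>0$ such that, if $\eta\le\eta_0$,
problem \eqref{euler}, \eqref{bc}, \eqref{ic} has a global entropy solution
satisfying \eqref{main1}.
\end{theorem}

\begin{proof}
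Denote the approximations by $X^h=(V^h,b^h)$. By Lemma \ref{lem:boot}, they
have uniformly bounded variation, $\int x|V^h|\dd x\le\delta$, and
\[
\|V^h(t)-V^h(t')\|_{L^1}+|b^h(t)-b^h(t')|\le C(|t-t'|+h).
\]
By Helly's theorem, a subsequence converges in $L^1\times\R$, locally
uniformly in $t$, to a Lipschitz curve $X(t)$. The associated functions $J$,
$\psi$, $N$ converge locally uniformly, and $J_x$ and $R$ converge in
$L^1_{\rm loc}$. By lower semicontinuity and Fatou's lemma,
\begin{equation}\label{lim}
\sup_t\big(\|X(t)\|_0+\|V(t)\|_1\big)+\int_0^\infty D(X(t))\dd t\le C\eta .
\end{equation}

Let $\chi\in C^1_c((0,\infty)\times[1,\infty))$; it need not vanish at the
wall. By (F2) and (F3), the fronts satisfy the jump conditions up to a total
error $O(\vartheta)$ at each time. A restart changes $\cU$ by
$hD\cU(V_j^-)G_j+O(h^2)$. Therefore
\[
\iint\big(\cU(V)\chi_t+\cF(V)(J\chi)_x+D\cU(V)G\,\chi\big)\dd x\dd t
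+\lim_{h\to0}\int\cF(V^h(t,1+))\chi(t,1)\dd t=0 .
\]
Thus $X$ solves \eqref{sys}. Since $V$ is locally in $BV$ up to the wall, the
same identity holds with the trace $\cF(V(t,1+))$ in the last term. Hence
$\cF(V^h(\cdot,1+))$ converges weakly to $\cF(V(\cdot,1+))$. The first
component gives $\ut(t,1+)=b(t)$. The second, together with \eqref{bnew},
gives the equation for $b$ in \eqref{sysb}.

At a fixed $x$, the entropy increases when a shock passes, and it is not
changed by rarefactions or restarts. The non-physical fronts contribute
$O(\vartheta)$. So $S_t\ge0$. By Lemma \ref{lem:eq}, $(\ut-\psi,p,S)$ solves
\eqref{lag}, and it takes the initial data by \eqref{sub}.

By \eqref{pw}, \eqref{m}, and \eqref{lim},
\[
\int_1^\infty x|\psi_x|\dd x\le C\eta,\qquad
\int_1^\infty x^{-1/2}\big(|\psi|+|\psi_x|\big)\dd x\le CD_0(X).
\]
Hence \eqref{lim} implies \eqref{main1} in the variable $x$. Moreover $\psi$
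is continuous in $t$ with values in $L^1$, by dominated convergence. The map
$x\mapsto r(t,x)$ has $r_t=u$ and $r_x=v/J=1+O(\delta)$. Returning to the
variable $r$ completes the proof.
\end{proof}

\begin{theorem}\label{thm:st}
Let $U_0$ and $U_0'$ both satisfy the hypothesis of Theorem \ref{thm:ex}. Then
the corresponding solutions satisfy \eqref{main2}.
\end{theorem}

\begin{proof}
We construct both solutions along a common subsequence. By Theorem
\ref{thm:un} below, whose proof is independent of this one, the limits do not
depend on that choice. Lemmas \ref{lem:stab} and \ref{lem:boot}, \eqref{init},
and Fatou's lemma give
\[
\|X(t)-X'(t)\|_0\le C\int_1^\infty x|U_0-U_0'|\dd x .
\]
Since $u=\ut-\psi$, estimate \eqref{dJ} gives \eqref{main2} in the Lagrangian
variable.

It remains to change variables. Let $\phi,\phi'$ be increasing bijections of
$[1,\infty)$ with derivatives in $[\frac12,2]$. By Fubini's theorem,
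\begin{equation}\label{cv}
\int_1^\infty s\,|g(\phi(s))-g(\phi'(s))|\dd s
\le C\sup|\phi-\phi'|\int_1^\infty s\,|\mathrm dg| .
\end{equation}
At time $0$, the definition of $x$ gives
$\sup_r|x-x'|\le C\int r|\rho_0-\rho_0'|\dd r$. By \eqref{cv}, the Lagrangian
distance of the data is bounded by a multiple of the right side of
\eqref{main2}. At time $t$, \eqref{J} gives
$\sup_x|r-r'|\le C\|X(t)-X'(t)\|_0$. By \eqref{cv} and \eqref{main1}, the
estimate transfers back to the variable $r$.
\end{proof}

\begin{remark}
Summing \eqref{main2} over dyadic intervals bounds $\|U(t)-U'(t)\|_{L^1}$ by
the same right side. The logarithm in \eqref{main2} comes only from the
near-field term $\psi=O(x^{-2})$; it is absent from the estimate for $\ut$.
\end{remark}

\section{Uniqueness of Entropy Solutions}

Let $U$ be an entropy solution with $\sup_t\TV\,U(t)\le\delta_0$. No weighted
bound is assumed. Put $z=r-1$, and extend $\rho$ and $S$ evenly and $u$ oddly
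to $z<0$. By \eqref{bc}, $Y=(\rho,\rho u,\rho E)$ is an entropy solution on
the whole line of
\begin{equation}\label{bal}
Y_t+f(Y)_z=\mathsf G(Y),\qquad
\mathsf G(Y)=-\frac{2\sgn z}{1+|z|}\,u\,(\rho,\ \rho u,\ \rho E+p),
\end{equation}
where $f$ is the planar Euler flux. Its characteristic speeds lie in $(-2,2)$.
Let $\mathscr S$ be the standard Riemann semigroup of $f$ \cite{Br}, and let
$Y_*$ be the background state.

On functions of small variation with $Y-Y_*\in L^1$, the map $\mathsf G$ is
Lipschitz in $L^1$, and $\TV\,\mathsf G(Y)\le C\,\TV\,Y$. Under these
conditions, Colombo--Guerra \cite{CG} proved the following. There are
$T_0,\delta_1>0$, increasing domains $\mathcal D_t$ containing all such $Y$
with $\TV\,Y\le\delta_1$, and maps
$\mathscr P_s:\mathcal D_t\to\mathcal D_{t+s}$ for $t+s\le T_0$. These maps
have the semigroup property, are uniformly $L^1$--Lipschitz in $Y$ and $s$,
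and satisfy
\begin{equation}\label{tan}
\|\mathscr P_sY-\mathscr S_sY-s\mathsf G(Y)\|_{L^1}=o(s)\qquad\text{as }s\to0 .
\end{equation}

The next lemma adapts the argument of Bressan--De Lellis \cite{BDL} to the
presence of a source.

\begin{lemma}\label{lem:loc}
If $\delta_0$ is small, then for a.e.\ $\tau$,
\[
\|Y(\tau+s)-\mathscr S_sY(\tau)-s\mathsf G(Y(\tau))\|_{L^1}=o(s)
\qquad\text{as }s\downarrow0 .
\]
\end{lemma}

\begin{proof}
By \eqref{bal}, $Y$ is locally Lipschitz in $t$ with values in $L^1$. Hence it
is locally $BV$ in $(t,z)$. Let $m_t=|D_zY(t)|$. Almost every $\tau$ has two
properties:
\begin{itemize}
\item[(a)] every point $(\tau,z)$ is a point of approximate continuity or an
approximate jump point, since the remaining points form an
$\mathcal H^1$--null set \cite{AFP};
\item[(b)] $\tau$ is a Lebesgue point of $t\mapsto\int\chi\dd m_t$ for every
$\chi$ in the separable space $C([-\infty,\infty])$.
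\end{itemize}
Fix such a $\tau$.

\emph{Near a point $z_0$.} By (a), the rescalings $Y(\tau+st,z_0+sz)$ converge
to a constant or to a single jump along a line. They are uniformly Lipschitz
in $t$ with values in $L^1_{\rm loc}$, so the convergence holds for each $t$.
The limit is an entropy solution of the homogeneous system with the Riemann
data $Y(\tau,z_0\pm)$. A small jump that satisfies the entropy inequality
satisfies Lax's conditions, so the limit is the Riemann solution. The
rescalings of $\mathscr S_tY(\tau)$ have the same limit. Thus
\begin{equation}\label{near}
\int_{|z-z_0|<2s}|Y(\tau+s)-\mathscr S_sY(\tau)-s\mathsf G(Y(\tau))|\dd z=o(s).
\end{equation}
By lower semicontinuity of the variation, we also have
\begin{equation}\label{atom}
\liminf_{s\to0}m_{\tau+s}\big((z_0-2s,z_0+2s)\big)\ge m_\tau(\{z_0\}).
\end{equation}

\emph{Away from finitely many points.} Given $\varepsilon>0$, remove finitely
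many points from $\R$ so that each remaining open interval $I$ has
$m_\tau(I)\le\varepsilon$. Let $I_s$ consist of the points of $I$ at distance
more than $2s$ from its finite endpoints. Take $0\le\chi\le1$ continuous,
equal to $1$ near $\bar I$, with $\int\chi\dd m_\tau$ arbitrarily close to
$m_\tau(\bar I)$. Using (b), and \eqref{atom} at the endpoints, we get
\begin{equation}\label{avg}
\limsup_{s\to0}\frac1s\int_0^sm_{\tau+t}(I_t)^2\dd t\le m_\tau(I)^2 .
\end{equation}

Let $\bar Y$ be a value of $Y(\tau)$ on $I$, and let $A=Df(\bar Y)$. Let
$Y^\flat(s)$ solve $Y^\flat_s+AY^\flat_z=0$ with $Y^\flat(0)=Y(\tau)$. The
function $Y$ solves the same linear system with the source
$\mathsf G(Y)+(AY-f(Y))_z$. At time $\tau+t$, the second term has mass on
$I_t$ at most $C\sup_{I_t}|Y-\bar Y|\,m_{\tau+t}(I_t)$. By continuity in
$L^1$,
\[
\sup_{I_t}|Y(\tau+t)-\bar Y|\le m_{\tau+t}(I_t)+m_\tau(I)+o(1).
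\]
Duhamel's formula and \eqref{avg} now give
\[
\|Y(\tau+s)-Y^\flat(s)-s\mathsf G(Y(\tau))\|_{L^1(I_s)}
\le Cs\,m_\tau(I)^2+o(s).
\]
The same bound holds for $\|\mathscr S_sY(\tau)-Y^\flat(s)\|_{L^1(I_s)}$.
Indeed, by finite propagation speed and Glimm's estimate, the variation of
$\mathscr S_tY(\tau)$ on $I_t$ is at most $Cm_\tau(I)$.

We sum over the intervals and use \eqref{near} at the removed points. The norm
in the lemma is then at most $C\varepsilon s\,m_\tau(\R)+o(s)$, and
$\varepsilon$ is arbitrary.
\end{proof}

\begin{theorem}\label{thm:un}
There is $\delta_0>0$ such that problem \eqref{euler}, \eqref{bc}, \eqref{ic}
has at most one entropy solution with $\sup_t\TV\,U(t)\le\delta_0$. For
$\eta_0$ small enough, the solution of Theorem \ref{thm:ex} belongs to this
class.
\end{theorem}

\begin{proof}
Choose $\delta_0$ so that Lemma \ref{lem:loc} applies and
$\TV\,Y(t)\le\delta_1$. For $t\le T_0$, the curve
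$\tau\mapsto\mathscr P_{t-\tau}Y(\tau)$ is Lipschitz in $L^1$ on $[0,t]$. Its
increment from $\tau$ to $\tau+s$ is at most
$C\|Y(\tau+s)-\mathscr P_sY(\tau)\|_{L^1}$. By \eqref{tan} and Lemma
\ref{lem:loc}, this is $o(s)$ for a.e.\ $\tau$. The curve is therefore
constant, and $Y(t)=\mathscr P_tY(0)$. Repeating the argument on successive
intervals of length $T_0$ proves uniqueness. The last assertion follows from
\eqref{main1}.
\end{proof}

\begin{remark}
The proof uses the space dimension in an essential way. In dimension $n$, the
analogous correction of the velocity leaves the linear term
$\frac14(n-1)(n-3)\varphi/x^2$ in the source, and our estimates do not control
it. Cylindrical flows are therefore not covered. Neither are flows that reach
the origin.
\end{remark}

\end{document}
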